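\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}

\title{Classification of Pure States for Ferroelectric Six-Vertex Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we classify the pure states of the ferroelectric six-vertex model. It was known that there is a lens-shaped set $\mathfrak{H}$ of slopes carrying no pure state, and that each slope on $\partial \mathfrak{H}$ carries exactly one. We show that every slope in $(0,1)^2$ outside of $\overline{\mathfrak{H}}$ also carries exactly one. This proves the conjecture that a pure state of this model with slope in $(0,1)^2$ is determined by that slope. The proof compares the six-vertex model, which is not monotone in this phase, with a convex nearest-neighbor interface model whose transfer matrix commutes with its own.
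\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}

Given a lattice model, one would like to list its pure states, that is, its translation-invariant, ergodic Gibbs measures. For dimer models this list is known. Sheffield \cite{She} proved that each non-extremal slope is carried by exactly one pure state, and Kenyon--Okounkov--Sheffield \cite{KOS} determined how these states behave.

In this paper we take up the same question for the six-vertex model with positive weights $(a_1,a_2,b_1,b_2,c_1,c_2)$ in its \emph{ferroelectric phase}, where
\begin{equation*}
\Delta = \frac{a_1a_2+b_1b_2-c_1c_2}{2\sqrt{a_1a_2b_1b_2}} > 1.
\end{equation*}
The answer here has a different shape. Bukman--Shore \cite{BS} predicted in 1995 that an explicit open ``lens'' $\mathfrak{H}$ divides the slopes $(s,t)\in(0,1)^2$ into three regimes.
\begin{enumerate}
\item Slopes in $\mathfrak{H}$ should carry no pure state.
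\item Slopes on $\partial\mathfrak{H}$ should carry states with Kardar--Parisi--Zhang behavior.
\item Slopes outside of $\overline{\mathfrak{H}}$ should carry liquid states.
\end{enumerate}

Aggarwal constructed and analyzed the states of the second regime in \cite{Agg18}. In \cite{Agg} he showed that they are the only ones of their slopes, and he established the first regime. That work left open both existence and uniqueness in the third regime. It also recorded the conjecture that no slope in $(0,1)^2$ carries two pure states.

The available methods do not reach this conjecture. The one of \cite{Agg} requires the stochastic partition function of an $N\times N$ box to be at least $e^{-o(N^2)}$, which is false outside of $\overline{\mathfrak{H}}$. The general theory of random surfaces \cite{She,LT} rests on monotonicity of the heights in the boundary data. This holds when $c_1c_2\ge\max\{a_1a_2,b_1b_2\}$ and fails throughout the ferroelectric phase. The recent advances on fluctuations and limit shapes in \cite{DKLM,BO} concern $\Delta<1$. Even a formula for the free energy would not suffice, since it would not prevent two states of the same slope from coexisting.

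Our result is that each slope in the third regime carries exactly one pure state. This proves the conjecture and completes the list of pure states with slopes in $(0,1)^2$. We do not address the size of the height fluctuations in these states.

Let us outline the proof. After a gauge transformation, the six-vertex transfer matrix commutes with the kernel
\begin{equation}
\label{kernel}
\prod_x \big(1-q^{h'(x)-h(x)+1}\big) \mathbf{1}_{h'(x)\ge h(x)},
\end{equation}
acting on height profiles $h,h'$; here $q\in(0,1)$ depends only on $\Delta$. This kernel is a member (the case $x=y=-q$) of the two-parameter family of Lazarescu--Pasquier \cite{LP}. What matters for us is that it is the transfer matrix of an interface model with a \emph{convex} nearest-neighbor potential, to which the results of \cite{She} apply. We call this the convex model.

Commutation identifies the leading eigenvectors of the two models on a cylinder. By itself this says nothing about an arbitrary pure state $\mu$, which need not be a limit of cylinder measures. So, we first attach half-planes of the convex model above and below a strip sampled from $\mu$, in such a way that the whole is a Gibbs measure. We then expel the six-vertex rows to infinity by Yang--Baxter moves, of the kind used in \cite{GM,BB}. What remains is a Gibbs measure for the convex model that contains a line of $\mu$ but is only known to be invariant under horizontal translations.

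Next, we show that such a measure is also vertically invariant, provided that it is delocalized. We rule out localization by a planar percolation argument, related to the non-coexistence argument in Chapter 9 of \cite{She}, in which one further commuting row makes up for the missing symmetry. This determines the law of a line of $\mu$. Finally, a six-vertex row becomes monotone once the line beneath it is fixed, and this lets us recover $\mu$ one row at a time.

\subsection{Gibbs Measures for the Six-Vertex Model}

An \emph{arrow configuration} is a quadruple $(i_1,j_1;i_2,j_2)\in\{0,1\}^4$ with $i_1+j_1=i_2+j_2$. Its entries record whether the edges below, to the left of, above, and to the right of a vertex are occupied. The six possibilities have weights
\begin{align*}
&w(0,0;0,0)=a_1; \qquad w(1,0;1,0)=b_1; \qquad w(1,0;0,1)=c_1;\\
&w(1,1;1,1)=a_2; \qquad w(0,1;0,1)=b_2; \qquad w(0,1;1,0)=c_2,
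\end{align*}
and $w=0$ on all other quadruples. A \emph{six-vertex ensemble} is a set of occupied edges of $\Z^2$ that gives an arrow configuration at each vertex. A probability measure on ensembles is a \emph{Gibbs measure} if, given the ensemble outside of any finite domain, its law inside is proportional to the product of the vertex weights. It is a \emph{pure state} if it is moreover invariant and ergodic under the translations of $\Z^2$. Its \emph{slope} is $(s,t)$, where $s$ and $t$ are the probabilities that a vertical and a horizontal edge are occupied, respectively.

\subsection{Results}

Assume that $\Delta>1$ and $a_1a_2>b_1b_2$; the case $a_1a_2<b_1b_2$ reduces to this one by the symmetry in Section 1.3 of \cite{Agg}. Define $0<B_1<B_2<1$ by
\begin{equation*}
B_1=\big(\Delta-\sqrt{\Delta^2-1}\big)\sqrt{\frac{b_1b_2}{a_1a_2}}; \qquad B_2=\big(\Delta+\sqrt{\Delta^2-1}\big)\sqrt{\frac{b_1b_2}{a_1a_2}},
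\end{equation*}
and set
\begin{equation*}
q=\frac{B_1}{B_2}; \qquad \varphi(z)=\frac{(1-B_1)z}{(B_2-B_1)z+1-B_2}; \qquad \mathfrak{H}=\big\{(s,t)\in(0,1)^2: t<\varphi(s),\ s<\varphi(t)\big\}.
\end{equation*}

The following theorem is our main result.

\begin{thm}
\label{main}
Fix $a_1,a_2,b_1,b_2,c_1,c_2>0$ with $a_1a_2>b_1b_2$ and $\Delta>1$. For every $(s,t)\in(0,1)^2\setminus\overline{\mathfrak{H}}$, the six-vertex model with these weights has exactly one pure state $\mu_{s,t}$ of slope $(s,t)$.
\end{thm}

Together with Theorem 1.2 of \cite{Agg}, which treats $\overline{\mathfrak{H}}$, it yields the full classification.

\begin{cor}
Under the same assumptions, a slope in $(0,1)^2$ carries no pure state if it lies in $\mathfrak{H}$, and exactly one otherwise.
\end{cor}

By Corollary 3.2 of \cite{Agg}, the Gibbs measures of our model are those of the \emph{stochastic} model, with weights $(1,1,B_1,B_2,1-B_1,1-B_2)$. We use these weights from now on. Reflection in the diagonal leaves $B_1$ and $B_2$ unchanged, so it suffices to treat $t>\varphi(s)$. In that case the proof also describes $\mu_{s,t}$.

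\begin{thm}
\label{description}
Fix $(s,t)\in(0,1)^2$ with $t>\varphi(s)$. There exists $\gamma>0$ such that the following hold.
\begin{enumerate}
\item Consider the model on the cylinder $(\Z/N\Z)\times\Z$, with $\lfloor sN\rfloor$ occupied vertical edges on each level and an additional weight $e^{\gamma}$ for each occupied horizontal edge. As $N$ tends to $\infty$, it converges locally to $\mu_{s,t}$.
\item The marginal of $\mu_{s,t}$ on the vertical edges of one level is the line marginal of the measure $\pi_{s,\gamma}$ for the convex model, defined in Section \ref{Convex}.
\end{enumerate}
\end{thm}

This paper is organized as follows. Section \ref{Preliminaries} collects notation and known results. In Section \ref{Comparison} we show that the two models commute, and we prove Theorems \ref{main} and \ref{description} assuming Propositions \ref{lineprop} and \ref{rowprop}. The latter proposition is proved in Section \ref{Extension} and the former in Section \ref{Lines}.

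\section{Preliminaries on Height Functions}
\label{Preliminaries}

In this section we set notation for the two models, recall their variational principles, and record some consequences of monotonicity for the convex one.

\subsection{Lines and Words}
\label{Words}

A \emph{line} is a function $h:\Z\to\Z$ with increments in $\{0,1\}$. We call an increment $1$ a \emph{particle} and an increment $0$ a \emph{hole}. The line has \emph{density} $s$ if $h(x)/x$ tends to $s$ as $|x|$ tends to $\infty$. Set $\omega(m)=1-q^{m+1}$ for $m\ge0$, and $\omega(m)=0$ for $m<0$. A lower line $h$ and an upper line $h'$ may bound a row of either of the following types.
\begin{itemize}
\item In a \emph{$\sT$-row}, $j=h-h'$ takes values in $\{0,1\}$, and the site $x$ has weight
\begin{equation*}
w\big(h(x+1)-h(x),\,j(x);\ h'(x+1)-h'(x),\,j(x+1)\big).
\end{equation*}
\item In a \emph{$\sC$-row}, the \emph{gap} $h'-h$ is nonnegative, and the site $x$ has weight $\omega\big(h'(x)-h(x)\big)$.
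\end{itemize}
For $\beta\in(0,1)$, a \emph{$\sT'$-row} is defined as a $\sT$-row but with $(B_1,B_2)$ replaced by $\big(q(1-\beta),1-\beta\big)$.

A \emph{word} is a sequence of row types. A \emph{configuration} for it is a sequence of lines $h_y=h(\cdot,y)$ such that $(h_y,h_{y+1})$ bounds a row of the $y$-th type. Unless stated otherwise, configurations are taken modulo an additive constant. The word with only $\sT$-rows gives the six-vertex model, and the one with only $\sC$-rows is the \emph{convex model}.

For a finite set $\Lambda$, let $\sG_\Lambda(\cdot\,|\,h)$ be the law on configurations agreeing with $h$ off $\Lambda$ that is proportional to the weights. A measure is \emph{Gibbs} if it is preserved by these kernels. It suffices to check this when $\Lambda$ is a single site, since two configurations that agree off a finite set are connected by changing one height at a time.

Let $\tau h(x,y)=h(x+1,y)$. We call a measure \emph{stationary} if it is preserved by $\tau$, and \emph{invariant} if it is preserved by all translations of $\Z^2$. Under a stationary measure, a $\tau$-invariant event agrees almost surely with a tail event. So, under a stationary Gibbs measure, such an event is almost surely unaffected by finite modifications of the configuration, and the $\tau$-ergodic components are again Gibbs.

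\subsection{Free Energies}

Let $\mu$ be an invariant measure for one of the two models. For the convex model we define its slope to be $(s,r)$, where $s$ is the mean horizontal increment and $r$ is the mean gap, assumed to be finite. In either model, let $F(\mu)$ be the specific entropy of $\mu$ plus the expected logarithm of the weight of a site. The horizontal increments and one column determine all heights, so this entropy equals that of the horizontal increments alone.

The functional $F$ is affine and upper semicontinuous. More generally, subadditivity of entropy gives the following.
\begin{itemize}
\item[(E)] Suppose that random configurations on growing rectangles or cylinders, averaged over translations, converge locally to $\mu$. Then the entropy of their horizontal increments plus their expected log weight is at most $F(\mu)+o(1)$ per site.
\end{itemize}
Let $S_\sT(s,t)$ and $S_\sC(s,r)$ be the suprema of $F$ over invariant measures of the given slope. A measure attaining the supremum for its slope is a \emph{maximizer}. Both functions are concave and bounded. Hence $S_\sC$ is nondecreasing in $r$, and it follows that both are upper semicontinuous.

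\begin{lem}[{\cite[Section 4]{LT}}]
\label{variational}
Fix $(s,t)\in(0,1)^2$. Any six-vertex maximizer of slope $(s,t)$ is a Gibbs measure. The partition function of an $n\times n$ box, with boundary heights that admit a filling and lie within $o(n)$ of $sx-ty$, is $\exp\big(n^2S_\sT(s,t)+o(n^2)\big)$.
\end{lem}

By the ergodic theorem, a sample from an ergodic invariant measure lies within $o(n)$ of a linear function on an $n\times n$ box, with high probability. For a pure state $\mu$, the expected log partition function of the box is also $n^2F(\mu)+o(n^2)$. Thus, every pure state with slope in $(0,1)^2$ is a maximizer. We will further use the following standard construction.

\begin{lem}
\label{gluing}
Let $\mu$ be an ergodic invariant measure for either model, with slope in $(0,1)^2$ or $(0,1)\times(0,\infty)$, respectively. For each $n$, let $h^\circ$ be a configuration within $o(n)$ of the corresponding linear function on an $n\times n$ box. Then there is a random configuration that equals $h^\circ$ on the boundary of the box and, with high probability, equals a sample from $\mu$ at all but $o(n^2)$ sites. Its entropy plus its expected log weight is at least $n^2F(\mu)-o(n^2)$.
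\end{lem}

\begin{proof}
Let $\phi^\pm$ be the largest and smallest fillings of the boundary data. Since the slope is interior, there is $c>0$ such that, at distance $d$ from the boundary, $\phi^+$ is above and $\phi^-$ is below the linear function by at least $cd-o(n)$. So, if $h$ is sampled from $\mu$, then with high probability $(h\wedge\phi^+)\vee\phi^-$ equals $h$ off a boundary layer of width $o(n)$. The last statement holds since the increments are binary and the nonzero weights are bounded away from $0$ and $\infty$.
\end{proof}

The next lemma is the only place where the hypothesis $t>\varphi(s)$ is used to produce a positive field.

\begin{lem}
\label{field}
Fix $s\in(0,1)$. We have $S_\sT\le0=S_\sT\big(s,\varphi(s)\big)$, and $S_\sT(s,t)<0$ for $t>\varphi(s)$. Consequently, each $t\in\big(\varphi(s),1\big)$ maximizes $t'\mapsto S_\sT(s,t')+\gamma t'$ for some $\gamma>0$.
\end{lem}

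\begin{proof}
The fillings of a box with given entering arrows have total weight $1$, so $F\le0$. Equality holds for the state of slope $\big(s,\varphi(s)\big)$ from \cite{Agg18}, which is sampled vertex by vertex using the stochastic weights.

Suppose that $S_\sT(s,t)=0$, and take a maximizer. Each of its ergodic components has $F=0$. A component with slope on the boundary of $[0,1]^2$ has no entropy, so it is the empty or the full ensemble. Any other component is a pure state. Its partition function $Z$ on an $n\times n$ box satisfies $Z\le1$ and $\E[\log Z]=o(n^2)$, so $Z\ge e^{-o(n^2)}$ with high probability. Proposition 3.6 of \cite{Agg} states that a pure state with this property is one of those from \cite{Agg18}. Thus all components have slopes on the graph of the concave function $\varphi$, and $t\le\varphi(s)$. The last claim follows from the concavity of $S_\sT$.
\end{proof}

\subsection{The Convex Model}
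\label{Convex}

Since $\omega$ is strictly log-concave on $\Z_{\ge0}$, the convex model (after multiplying $\omega(m)$ by $e^{-\gamma m}$, which does not change the Gibbs property) is given by a simply attractive potential in the sense of \cite{She}.

\begin{lem}[{\cite[Chapters 8 and 9]{She}}]
\label{sheffield}
The function $S_\sC$ is strictly concave on $(0,1)\times(0,\infty)$. Each slope in this set has a unique ergodic maximizer. It is a Gibbs measure with trivial tail, and it is not the image of a Gibbs measure on height functions that are not taken modulo constants.
\end{lem}

Fix $s\in(0,1)$ and $\gamma>0$. Abbreviate $S(r)=S_\sC(s,r)$, and set
\begin{equation*}
p_\sC=\max_{r\ge0}\big(S(r)-\gamma r\big); \qquad p_\sT=\max_{t\in[0,1]}\big(S_\sT(s,t)+\gamma t\big).
\end{equation*}
The first maximum is attained at a unique $r_0$, and $r_0>0$. To see the latter, note that $S(0)=\log(1-q)$. Take a Bernoulli line of density $s$ and raise it by one every $k$ rows. At each site with a hole to its left and a particle to its right, each of these jumps may be advanced independently by any of $0,1,\ldots,k-1$ rows. This gives $S(1/k)\ge S(0)+s(1-s)k^{-1}\log k$.

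Let $\pi=\pi_{s,\gamma}$ be the ergodic maximizer of slope $(s,r_0)$, and let $\nu=\nu_{s,\gamma}$ be its marginal on a line. Tail triviality implies that $\nu$ is mixing. By strict concavity and the ergodic decomposition,
\begin{equation}
\label{characterization}
\text{$\pi$ is the only invariant measure of some slope $(s,r)$ with $F-\gamma r\ge p_\sC$.}
\end{equation}

The weight $W$ of the convex model satisfies $W(f)W(g)\le W(f\wedge g)W(f\vee g)$. So the four functions theorem \cite{AD} applies. In particular, $\sG_\Lambda(\cdot\,|\,h)$ is positively associated, and it is stochastically increasing in $h$. We write $\preceq$ for stochastic domination.

Set $\Lambda_n=[-n,n]^2$. Call $h$ \emph{smooth} if the laws of $f(0)$ under $\sG_{\Lambda_n}(df\,|\,h)$ are tight, and \emph{rough} otherwise. This is a tail property. By monotonicity, it is shared by any two configurations with bounded difference, such as $h$ and $\tau h$. By a \emph{state} we mean an extremal Gibbs measure on height functions that are not taken modulo constants.

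\begin{lem}
\label{dichotomy}
Sample $h$ from a Gibbs measure for the convex model.
\begin{enumerate}
\item On the event that $h$ is smooth, $\sG_{\Lambda_n}(\cdot\,|\,h)$ almost surely converges locally to a state $\lambda_h$. If the measure is stationary, then $\lambda_{\tau h}=\tau\lambda_h$ almost surely.
\item On the event that $h$ is rough, $\max_k\sG_{\Lambda}\big(f(0)=k\,|\,h\big)$ tends to $0$ in probability along any sequence of boxes $\Lambda$ increasing to $\Z^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Lift the measure to a $\sigma$-finite one by distributing $h(0)$ according to counting measure. The kernels $\sG_\Lambda$ then act on $L^2$ as a decreasing family of orthogonal projections. So, along any exhaustion, $\sG_\Lambda\mathbf{1}_{h(0)=k}$ converges in $L^2$ to a tail-measurable function $\phi_k$ that does not depend on the exhaustion.

Let $\mathcal{S}=\{\sum_k\phi_k>0\}$. The integral of $\sG_\Lambda\mathbf{1}_{h(0)=0}$ over $\mathcal{S}^c\cap\{h(0)=0\}$ tends to $0$. This integral is the expectation, on $\mathcal{S}^c$, of $\sum_k\sG_\Lambda\big(f(0)=k\,|\,h\big)^2$. So the second conclusion holds on $\mathcal{S}^c$.

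The set $\mathcal{S}$ is covered by the tail events $\{\phi_k>1/i\}$, which have finite measure. On each of them the lift is a multiple of a Gibbs probability measure. Hence $\sG_{\Lambda_n}(\cdot\,|\,h)$ converges there to the conditional law given the tail, which is extremal \cite[Chapter 7]{Geo}. This gives the first conclusion on $\mathcal{S}$, and it shows that $\mathcal{S}$ is almost surely the event of smoothness.
\end{proof}

By Lemma \ref{sheffield}, a sample from $\pi$ is almost surely rough. Setting $\kappa_n(h)=\max_k\sG_{\Lambda_n}\big(f(0)=k\,|\,h\big)$, we deduce that $\E_\pi[\kappa_n]$ tends to $0$. The next definition retains what we will need from this.

\begin{definition}
\label{tame}
Consider a stationary measure for a word whose rows are of type $\sC$ at all large heights. It is \emph{tame above} if, almost surely, all lines have density $s$ and $h(0,y)$ tends to $\infty$ with $y$, and if
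\begin{equation*}
\inf_n\liminf_{y\to\infty}\E\big[\kappa_n\big(h(\cdot,\cdot+y)\big)\big]=0.
\end{equation*}
\emph{Tame below} is defined symmetrically, and \emph{tame} means both.
\end{definition}

By Fatou's lemma, tameness passes to almost every $\tau$-ergodic component. It also passes from $h$ to $h'$ if $|h-h'|\le K$, since then $\kappa_n(h')\le(2K+1)\kappa_n(h)$ by monotonicity.

\subsection{Cluster Swapping}
\label{Swapping}

Here we recall the cluster swapping of \cite[Chapter 8]{She}, in a form suited to our model. A \emph{Gibbs pair} is a random pair $(f,g)$ of configurations of the convex model, taken modulo a common constant, that is Gibbs for the product of the two weights.

Attach independent uniform variables $U_e\in[0,1]$ to the edges, and define a graph $\cO(f,g)$ on the vertex set $\{g>f\}$. It contains all horizontal edges between these vertices. It contains the vertical edge $e$ from such a vertex $u$ up to such a vertex $v$ if
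\begin{equation*}
U_e<1-\frac{\omega\big(g(v)-f(u)\big)\,\omega\big(f(v)-g(u)\big)}{\omega\big(f(v)-f(u)\big)\,\omega\big(g(v)-g(u)\big)}.
\end{equation*}
By strict log-concavity, the right side is positive, and $\cO(f,g)$ is increasing in $g$ and decreasing in $f$.

Given the unordered pairs $\{f(v),g(v)\}$, the signs of $g-f$ form a ferromagnetic Ising model, whose horizontal couplings are infinite. The graph $\cO(f,g)\cup\cO(g,f)$ is its Edwards--Sokal bond configuration. Therefore:
\begin{itemize}
\item[(S)] The law of $(f,g)$ is unchanged if $f$ and $g$ are exchanged on all finite clusters of $\cO(f,g)$ and of $\cO(g,f)$.
\end{itemize}

A \emph{run} is a maximal horizontal interval in $\{g>f\}$. It is connected in $\cO(f,g)$, and $g-f=1$ at its left end. For a stationary Gibbs pair, the mean number of runs per unit length at height $y$ is thus at most $\E\big[\kappa_n\big(g(\cdot,\cdot+y)\big)\big]$. We obtain:
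\begin{itemize}
\item[(R)] If $g$ is tame above, then this mean number tends to $0$ along a sequence of heights tending to $\infty$. The symmetric statement holds if $g$ is tame below.
\end{itemize}

\section{Comparison With the Convex Model}
\label{Comparison}

In this section we show that $\sT$-rows and $\sC$-rows commute, and we identify the leading eigenvalues of the two models on a cylinder. We then reduce our theorems to two propositions. Throughout, $s\in(0,1)$ and $\gamma>0$ are fixed.

\subsection{Commutation}

Let $\cL_N$ be the set of lines with $h(x+N)=h(x)+\lfloor sN\rfloor$. For $N$-periodic $\xi$, write $\Sigma\xi=\sum_{x=1}^N\xi(x)$. The following identity is a form of the Yang--Baxter equation. We verify it directly, since we need its local version.

\begin{lem}
\label{commutation}
Fix lines $h$ and $h''$. Consider the total weight of two rows from $h$ to $h''$, one of type $\sT$ (or $\sT'$) and one of type $\sC$, summed over the line between them. It does not depend on the order of the two rows in either of the following settings.
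\begin{enumerate}
\item The rows are restricted to an interval $[x_1,x_2]$, at both ends of which $h''=h-1$.
\item All lines lie in $\cL_N$, and weights are taken over one period.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat $\sT$, as $\sT'$ has the same value of $q$. Write $c_k=1-B_k$, $f_d=1-q^d$, and $d_x=h''(x)-h(x)+1$. If some $d_x$ is negative then both sums vanish, so assume otherwise.

The middle line is $h-j$ if the $\sT$-row is the lower one, and $h''+j$ if it is the upper one. In both cases the $\sC$-row has weight $f_{d_x+j(x)}$ at $x$. So, the two sums are given by alternating products of $2\times2$ matrices indexed by $j\in\{0,1\}$. In each, the site $x$ contributes $D_{d_x}$, where $D_d=\operatorname{diag}(f_d,f_{d+1})$. The edge from $x$ to $x+1$ contributes $A_i$ in the first order and $A'_{i'}$ in the second. Here $i$ and $i'$ are the increments of $h$ and $h''$ on that edge, and
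\begin{equation*}
A_0=\begin{pmatrix}1&0\\c_2&B_2\end{pmatrix};\quad
A_1=\begin{pmatrix}B_1&c_1\\0&1\end{pmatrix};\quad
A_0'=\begin{pmatrix}1&c_1\\0&B_2\end{pmatrix};\quad
A_1'=\begin{pmatrix}B_1&0\\c_2&1\end{pmatrix}.
\end{equation*}
Define
\begin{equation*}
M_d=q^{-d}\begin{pmatrix}(c_1-c_2q^{d+1})f_d&-c_1f_df_{d+1}\\-c_2f_df_{d+1}&(c_2-c_1q^d)f_{d+1}\end{pmatrix};\qquad
K_d=B_2q^{-d}\begin{pmatrix}c_1-c_2q^{d+2}&-c_1f_{d+1}\\-c_2f_{d+1}&c_2-c_1q^d\end{pmatrix}.
\end{equation*}
Multiplying out and using $B_1=qB_2$, we find that $M_dA_i=D_dK_{d-i}$ and $A_i'M_d=K_{d-i}D_d$ for $i\in\{0,1\}$. Since $d_x-i=d_{x+1}-i'$, this yields
\begin{equation}
\label{ybe}
M_{d_x}A_iD_{d_{x+1}}=D_{d_x}A'_{i'}M_{d_{x+1}}.
\end{equation}
Now, $M_0=(c_2-c_1)D_0$ is a nonzero multiple of $D_0$. Iterating \eqref{ybe} therefore gives the first claim, and also the second one if some $d_x=0$. If no $d_x$ vanishes, then \eqref{ybe} shows that the two products over a period are conjugate, since $\det M_d=-q^{-d}B_2(1-q)^2f_df_{d+1}\ne0$. So their traces agree.
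\end{proof}

In infinite volume, this allows us to exchange two rows.

\begin{lem}
\label{exchange}
Consider a stationary Gibbs measure whose lines have density $s$. Suppose that the two rows between $h_y$ and $h_{y+2}$ are of types $\sC$ and $\sT$ (or $\sT'$), in some order, and that the row below them is of type $\sC$. Then one can resample $h_{y+1}$ so as to obtain a stationary Gibbs measure for the word in which these two rows are exchanged.
\end{lem}

\begin{proof}
We first claim that $X=\{x:h_{y+2}(x)=h_y(x)-1\}$ is almost surely unbounded in both directions. Let $\Gamma$ be the lowest line with $\Gamma(0)=h_{y+2}(0)+1$. Replace $h_y$ by $h_y\vee\Gamma$. Replace $h_{y+1}$ by $h_{y+1}\vee\Gamma$ if the $\sC$-row is the lower one, and by $h_{y+1}\vee(\Gamma-1)$ otherwise. The result is a configuration with $0\in X$, and only finitely many heights have changed since $s\in(0,1)$. So the $\tau$-invariant event $\{X=\emptyset\}$ is null, and the claim follows by stationarity.

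In either order, the value of $h_{y+1}$ on $X$ is forced by $h_y$ and $h_{y+2}$. Resample $h_{y+1}$ independently between consecutive points of $X$, using the weights of the new word. The Gibbs property is then immediate at all sites not on the lines $h_y$ and $h_{y+2}$. For a site on one of these lines, choose points $x_1,x_2\in X$ on either side of it, and sum over $h_{y+1}$ on $[x_1,x_2]$. By Lemma \ref{commutation}, the resulting conditional law of the site is the same for both words. As that segment of $h_{y+1}$ was resampled from its Gibbs law for the new word, the property holds at this site too.
\end{proof}

\subsection{Markov Chains on the Cylinder}
\label{Cylinder}

For $h,h'\in\cL_N$, let $T(h,h')$, $T'(h,h')$, and $C(h,h')$ be the weights of the three kinds of rows over one period, each multiplied by $e^{-\gamma\Sigma(h'-h)}$. Since $\gamma>0$, the kernel $C$ acts on functions of $h$ modulo constants as a finite matrix with positive entries. Let $\psi$ and $\psi^*$ be its right and left Perron--Frobenius eigenvectors, with eigenvalue $\Theta_\sC$. They are invariant under $\tau$.

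By Lemma \ref{commutation}, $\psi$ and $\psi^*$ are also eigenvectors of $T$ and $T'$; let $\Theta_\sT$ be the eigenvalue for $T$. We obtain forward and backward Markov kernels
\begin{equation*}
P_\sC(h,h')=\frac{C(h,h')\psi(h')}{\Theta_\sC\,\psi(h)}; \qquad P^*_\sC(h,h')=\frac{\psi^*(h')C(h',h)}{\Theta_\sC\,\psi^*(h)},
\end{equation*}
and similarly $P_\sT$, $P^*_\sT$, and $P_{\sT'}$. All preserve the law proportional to $\psi^*\psi$. Any chain built from forward kernels, or from backward ones, has the Gibbs property off its initial line. The stationary chain with kernel $P_\sT$ is the cylinder model of Theorem \ref{description}.

Given the increments of the two lines in a step of $P_\sC$, the conditional probability that their minimal gap equals $c$ is at most
\begin{equation}
\label{mingap}
(1-q)^{-N}e^{-\gamma Nc}.
\end{equation}

Let $Z_Y(h,h')$ be the partition function of $Y$ consecutive $\sC$-rows from $h$ to $h'$, with all lines in $\cL_N$ and without the factors involving $\gamma$. It is nondecreasing in $h'$. In the next lemma, and in Section \ref{Slope}, we consider sequences along which $Y$ and $N/Y$ tend to $\infty$. Call a sequence of lines $h\in\cL_N$ \emph{flat} if, for every fixed $\ell$,
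\begin{equation*}
\sum_{x=1}^N\max_{0\le z\le\ell Y}\big|h(x+z)-h(x)-sz\big|=o(NY).
\end{equation*}
Since lines are Lipschitz, if $h$ is flat and $\Sigma|h'-h|=o(NY)$, then $h'$ is flat.

\begin{lem}
\label{strip}
Fix $K>0$. If $h$ and $h'$ are flat, and $\xi=h'-h$ takes values in $[0,KY]$, then
\begin{equation*}
\log Z_Y(h,h')=Y\sum_{x=1}^NS\Big(\frac{\xi(x)}{Y}\Big)+o(NY).
\end{equation*}
\end{lem}

\begin{proof}
Cut the strip into rectangles of width $\ell Y$. On all but a vanishing proportion of them, $h$ is within $o(Y)$ of a linear function of slope $s$, and $\xi$ is within $o(Y)$ of a constant $\rho Y$.

For the lower bound, take $\ell=1$ and fix the heights on the cuts to those of the configuration $h^\circ_y=\lfloor h+y\xi/Y\rfloor$. On a good square with $\rho\ge\delta$, apply Lemma \ref{gluing} to the ergodic maximizer of slope $(s,\rho)$; by compactness, the error is uniform in $\rho\in[\delta,K]$. On any other square use only $h^\circ$, whose log weight is at least $S(0)$ per site. Then let $\delta$ tend to $0$.

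For the upper bound, there are at most $2^{(K+1)Y}$ choices for the heights on each cut, which is negligible. Given these, a bad rectangle has log partition function at most $\log2$ per site. On a good one, the log partition function is the entropy plus the expected log weight of the Gibbs law. Any translation-averaged limit of these laws has horizontal slope within $K/\ell$ of $s$, and mean gap at most the limit of $\rho$. By (E), the contribution per site is at most $\sup_{|s'-s|\le K/\ell}S_\sC(s',\rho)+o(1)$. Now let $\ell$ tend to $\infty$, using the upper semicontinuity of $S_\sC$.
\end{proof}

Call an invariant six-vertex measure \emph{optimal} if it has some slope $(s,t)$ and $F+\gamma t=p_\sT$.

\begin{lem}
\label{eigenvalues}
As $N$ tends to $\infty$, we have $\log\Theta_\sC=Np_\sC+o(N)$ and $\log\Theta_\sT=Np_\sT+o(N)$. Every local limit point of the stationary $P_\sT$-chain is optimal and has line marginal $\nu$.
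\end{lem}

\begin{proof}
Each eigenvalue, raised to the power $Y$, dominates any diagonal entry of the $Y$-th power of its matrix. The lower bounds thus follow from Lemma \ref{strip} and Lemma \ref{variational}, applied to linear boundary data.

For either stationary chain, $\log\Theta$ equals the entropy rate plus the expectation of $\log C$ or $\log T$. By \eqref{mingap}, the increments account for all but $O(1)$ of the entropy rate. The mean gap in the $P_\sC$-chain stays bounded, since $\Theta_\sC\ge(1-q)^N$. So (E) shows that a limit point has $F-\gamma r$ or $F+\gamma t$, respectively, at least equal to the corresponding limit of $N^{-1}\log\Theta$. This gives the upper bounds and the optimality. By \eqref{characterization}, it also shows that the $P_\sC$-chain converges to $\pi$. The two chains have the same line marginal.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{description}}

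We now state the two propositions on which our results rest. The first will be proved in Section \ref{ProofLine} and the second in Section \ref{ProofRow}.

\begin{prop}
\label{lineprop}
Let $\mu$ be an optimal pure state of slope $(s,t)$, with $\varphi(s)<t<1$. Then its marginal on a line is $\nu_{s,\gamma}$.
\end{prop}

\begin{prop}
\label{rowprop}
Let $\mu_1$ and $\mu_2$ be optimal pure states of slope $(s,t)$, with $\varphi(s)<t<1$, that have the same line marginal. Suppose that, under both, the horizontal average of $j$ along a row is almost surely $t$. Then $\mu_1=\mu_2$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{description}, assuming Propositions \ref{lineprop} and \ref{rowprop}]
Fix $(s,t)\in(0,1)^2$ with $t>\varphi(s)$, and choose $\gamma$ by Lemma \ref{field}. Then every pure state of slope $(s,t)$ is optimal.

We first claim that, under any ergodic optimal measure, the sequence $\big(j(0,y)\big)_{y\in\Z}$ is mixing, where $j(x,y)=h(x,y)-h(x,y+1)$. Let the slope be $(s,t')$; by Lemma \ref{field}, $t'\ge\varphi(s)$. If $t'=1$, the sequence is constant. If $t'=\varphi(s)$, then the measure is the state from \cite{Agg18}, by Theorem 1.2 of \cite{Agg}, and the terms are independent. Otherwise, reflect the ensemble in the diagonal and interchange occupied and vacant edges. This preserves the stochastic weights, and it produces a pure state of slope $(1-t',1-s)$, where $1-s>\varphi(1-t')$. By Lemma \ref{field} and Proposition \ref{lineprop}, its line marginal is mixing, which proves the claim.

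Next, consider a stationary law $R$ of a single $\sT$-row, both of whose lines have law $\nu$. Write $t(R)=\E_R[j(0)]$. Let $F(R)$ be the specific entropy of $R$, minus that of $\nu$, plus the expected log weight of a site. Stacking copies of $R$ as a Markov chain gives an invariant measure with $F=F(R)$. Hence $F(R)+\gamma t(R)\le p_\sT$, and we call $R$ optimal if equality holds. Since conditioning reduces entropy, a row of an optimal measure with line marginal $\nu$ is optimal.

We claim that all optimal $R$ have the same value of $t(R)$. Given two of them, stack them alternately as a Markov chain, and shift vertically by $0$ or $1$ at random. This invariant measure is optimal. Its ergodic components have horizontal slope $s$, because $\nu$ is ergodic, so they are optimal as well. By the first claim, $n^{-1}\sum_{y=1}^n(-1)^yj(0,y)$ almost surely tends to $0$. Taking expectations before the random shift shows that the two values agree.

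Now let $\mu$ be a pure state of slope $(s,t)$. By Proposition \ref{lineprop}, its line marginal is $\nu$, so the law $R$ of one of its rows is optimal. The $\tau$-ergodic components of $R$ again have marginals $\nu$ and are optimal. So, by the second claim, the horizontal average of $j$ is almost surely $t$. Uniqueness now follows from Proposition \ref{rowprop}.

It remains to show existence and convergence. Let $[t_-,t_+]$ be the set on which $S_\sT(s,t')+\gamma t'$ is maximal; it contains $t$. Apply Lemma \ref{eigenvalues} with a field $\gamma'$, and let $\gamma'$ tend to $\gamma$ from above or from below. By \eqref{characterization}, $\pi_{s,\gamma'}$ converges to $\pi_{s,\gamma}$. So we obtain optimal measures of slopes $(s,t_+)$ and $(s,t_-)$, both with line marginal $\nu$. By the second claim, $t_-=t_+=t$.

Finally, take any limit point of the stationary $P_\sT$-chain with field $\gamma$. Its ergodic components have horizontal slope $s$ and are optimal. They therefore have slope $(s,t)$, and they are pure states by Lemma \ref{variational}. So $\mu_{s,t}$ exists, and it is the only limit point.
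\end{proof}

\section{Extension of Pure States}
\label{Extension}

In this section we attach half-planes of the convex model to a pure state. Their slope is controlled in Section \ref{Slope}, and the construction is carried out in Section \ref{Attach}. We then prove Proposition \ref{rowprop}.

\subsection{The Slope of a Half-Plane}
\label{Slope}

We will start the $P_\sC$-chain from a line about which we know only that it has the right density. Its fluctuations on very long scales could in principle change the vertical slope seen nearby. The following proposition shows that they do not.

\begin{prop}
\label{halfplane}
For each $N$, let $h_0\in\cL_N$ be random, with a stationary law. Suppose that these laws converge locally to that of a line that almost surely has density $s$. Let $h_1,h_2,\ldots$ evolve from $h_0$ under $P_\sC$. Then the laws of these configurations are tight. Under any limit point, $\big(h(0,Y)-h(0,0)\big)/Y$ tends to $r_0$ in probability, and the average of the first $Y$ vertical translates of the law tends to $\pi$. In particular, the limit point is tame above.
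\end{prop}

The proof uses a discrete concavity property of $G(h,h')=\log\big(Z_Y(h,h')\psi(h')\big)$. Both $Z_Y$ and $\psi$ are obtained from log-supermodular weights by summing out variables and, in the case of $\psi$, by taking a limit. So \cite{AD} implies that $G$ is supermodular on pairs $\mathbf{h}=(h,h')$. It is also unchanged by adding a common constant to both lines. These two properties imply (see \cite{Mur}) that
\begin{equation}
\label{midpoint}
\sum_{i=0}^{L-1}G(\mathbf{h}^i)\le\sum_{i=0}^{L-1}G\bigg(\bigg\lfloor\frac{\mathbf{h}^0+\cdots+\mathbf{h}^{L-1}+i}{L}\bigg\rfloor\bigg).
\end{equation}
Indeed, replacing two of the pairs $\mathbf{h},\mathbf{g}$ by $\mathbf{h}\wedge(\mathbf{g}+1)$ and $(\mathbf{h}-1)\vee\mathbf{g}$ preserves their sum and does not decrease the left side. Finitely many such steps bring all pairs within distance $1$ of each other. Sorting them using $\wedge$ and $\vee$ then produces the pairs on the right side.

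\begin{proof}[Proof of Proposition \ref{halfplane}]
It suffices to prove the two convergence statements along any sequence $(Y,N)$ for which $Y$ tends to $\infty$ and $N$ is sufficiently large in terms of $Y$. Tightness then follows from the first of them, since gaps are nonnegative. Set $a=\lceil r_0Y\rceil$ and
\begin{equation*}
Q_Y(h,h')=P_\sC^Y(h,h')=\Theta_\sC^{-Y}e^{-\gamma\Sigma(h'-h)}Z_Y(h,h')\frac{\psi(h')}{\psi(h)}\le1.
\end{equation*}
Write $h=h_0$, and call a sequence of lines $h'$ \emph{likely} if $Q_Y(h,h')\ge e^{-o(NY)}$. By \eqref{mingap}, with high probability $h_Y$ lies in a set of at most $2^{N+1}NY$ lines determined by $h$. Hence $Q_Y(h,h_Y)\ge e^{-N}$ with high probability. Passing to a subsequence, we may assume that $h$ is almost surely flat and $h_Y$ is almost surely likely. The next two steps are deterministic.

\emph{Step 1. If $h'$ is likely and $0\le h'-h\le KY$ for a constant $K$, then $\Sigma(h'-h)=r_0NY+o(NY)$.}

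Let $L=\ell Y$. Apply \eqref{midpoint} to the pairs $\tau^z(h,h')-\lfloor sz\rfloor$ for $0\le z<L$, all of which have the same value of $G$. This gives a rounding $(\tilde h,\tilde h')$ of their average with $G(\tilde h,\tilde h')\ge G(h,h')$. The difference $\tilde\xi=\tilde h'-\tilde h$ is within $1$ of the moving average of $h'-h$ over $L$ sites.

For fixed $\ell$, we have $|\tilde h-h|\le L+2$, and $\Sigma|\tilde h-h|=o(NY)$ by flatness. Set $Y'=\lceil(L+2)/r_0\rceil$ and $c=\lceil r_0Y'\rceil$. Lemmas \ref{strip} and \ref{eigenvalues} give
\begin{equation*}
1\ge Q_{Y'}(h,\tilde h+c)=e^{o(NY)}\frac{\psi(\tilde h)}{\psi(h)}.
\end{equation*}
We may let $\ell$ tend to $\infty$ so slowly that this bound on $\psi(\tilde h)/\psi(h)$, and the one on $\Sigma|\tilde h-h|$, remain valid. Then $Q_Y(\tilde h,\tilde h')\ge e^{-o(NY)}$. Moreover, both $\tilde h$ and $\tilde h'$ are flat, since the moving average changes by at most $K/\ell$ per site. Therefore,
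\begin{equation*}
e^{o(NY)}\ge\frac{Q_{2Y}(\tilde h,\tilde h'+a)}{Q_Y(\tilde h,\tilde h')}=\Theta_\sC^{-Y}e^{-\gamma aN}\frac{Z_{2Y}(\tilde h,\tilde h'+a)}{Z_Y(\tilde h,\tilde h')}.
\end{equation*}
Writing $\rho_x=\tilde\xi(x)/Y$ and applying Lemmas \ref{strip} and \ref{eigenvalues} again, we obtain
\begin{equation*}
\sum_{x=1}^N\bigg(2S\Big(\frac{\rho_x+r_0}{2}\Big)-S(\rho_x)-S(r_0)\bigg)\le o(N).
\end{equation*}
By strict concavity, the average of $|\rho_x-r_0|$ tends to $0$. Since $\Sigma\tilde\xi=\Sigma(h'-h)+O(N)$, this proves Step 1.

\emph{Step 2. We have $h_Y-h=r_0Y+o(Y)$ at all but $o(N)$ sites, and $\log Z_Y(h,h_Y)\ge NYS(r_0)-o(NY)$.}

By Lemmas \ref{strip} and \ref{eigenvalues}, $h+a$ is likely. Suppose that $g$ and $g'$ are likely and that $c\ge0$. Supermodularity, applied to $(h,g)$ and $(h+c,g'+c)$, gives
\begin{equation*}
Q_Y(h,g)\,Q_Y(h,g')\le Q_Y\big(h,g\wedge(g'+c)\big)\,Q_Y\big(h,(g-c)\vee g'\big).
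\end{equation*}
As $Q_Y\le1$, both lines on the right side are likely. Hence, so are
\begin{equation*}
h^-=h_Y\wedge(h+a); \qquad h^+=\big(h_Y\vee(h+a)\big)\wedge(h+a+Y).
\end{equation*}
Since $h^-\le h+a\le h^+$, Step 1 yields $\Sigma|h^\pm-h-a|=o(NY)$. This proves the first assertion, and it shows that $h^-$ is flat. The second assertion follows from $Z_Y(h,h_Y)\ge Z_Y(h,h^-)$ and Lemma \ref{strip}.

\emph{Step 3.} Step 2 and stationarity give the first convergence statement. Given $h$ and $h_Y$, the lines between them follow the Gibbs law with partition function $Z_Y(h,h_Y)$. Some column has total gap at most $2r_0Y$, so the horizontal increments account for all but $O(Y)$ of its entropy. By (E) and Step 2, any translation-averaged limit has $F\ge S(r_0)$. It has horizontal slope $s$, and its mean gap is at most $r_0$ by Step 2 and Fatou's lemma. So it equals $\pi$, by \eqref{characterization}. Tameness follows, since $\kappa_n$ is a bounded local function and $\E_\pi[\kappa_n]$ tends to $0$.
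\end{proof}

The symmetry $h(x,y)\mapsto-h(-x,-y)$ interchanges $P_\sC$ and $P^*_\sC$. So the same statements hold for the backward chain.

\subsection{Attaching Half-Planes}
\label{Attach}

\begin{lem}
\label{attach}
Let $\mu$ be an optimal pure state with slope $(s,t)\in(0,1)^2$.
\begin{enumerate}
\item For each $k\ge1$, there is a stationary measure on $(h_y)_{y\ge0}$ for the word $\sT^k\sC\sC\cdots$ whose first $k$ rows are distributed as under $\mu$. It is tame above, and it has the Gibbs property at all sites with $y\ge k$.
\item For each $\beta\in(0,1)$, there is a tame, stationary Gibbs measure for the word $\cdots\sC\sC\sT\sT'\sC\sC\cdots$, with the $\sT$-row bounded by $(h_0,h_1)$ and distributed as under $\mu$. The averages of its first $Y$ upward translates converge to $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h^\circ(x,y)=\big\lfloor(\lfloor sN\rfloor x-\lfloor tN\rfloor y)/N\big\rfloor$. Divide the cylinder into $N\times N$ blocks, fill them independently using Lemma \ref{gluing}, and apply a uniform translation. This gives a translation-invariant process of lines in $\cL_N$ that converges locally to $\mu$. Its entropy rate plus $\E\big[\log T(h_0,h_1)\big]$ is at least $Np_\sT-o(N)$, which is $\log\Theta_\sT-o(N)$ by Lemma \ref{eigenvalues}.

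By translation invariance, $\E\big[\log\psi(h_1)-\log\psi(h_0)\big]=0$. So, given any number of preceding lines, the law of the next one has mean relative entropy $o(N)$ with respect to $P_\sT$. The same is true in reverse time, with $P^*_\sT$.

For the first part, retain $h_0,\ldots,h_k$ and continue upward by $P_\sC$. For the second, retain $h_0$ and $h_1$; continue upward from $h_1$ by one step of $P_{\sT'}$ and then by $P_\sC$; and continue downward from $h_0$ by $P^*_\sC$. In both cases take a local limit point. Proposition \ref{halfplane} shows that one exists and has the stated properties, except possibly the Gibbs one.

To verify this, set $k=1$ in the second case. Given the lines below $h_k$, the law of $(h_y)_{y\ge k}$ has mean relative entropy $o(N)$ with respect to a chain that is exactly Gibbs at those sites. Fix a site $v$ with $y\ge k$ and a box $B$ containing $v$ and its neighbors. Take of order $N$ disjoint horizontal translates $(v_i,B_i)$. Under the exact chain, the heights $h(v_i)$ are conditionally independent given all others. So the chain rule and the convexity of relative entropy imply that the law of $h(v)$, given the heights in $B\setminus\{v\}$, has mean relative entropy $o(1)$ with respect to $\sG_{\{v\}}$. The limit thus has the Gibbs property at $v$. In the second case, the same argument in reverse time, conditioning on $(h_y)_{y\ge1}$, covers the sites with $y\le0$.
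\end{proof}

\subsection{Proof of Proposition \ref{rowprop}}
\label{ProofRow}

We show by induction on $k$ that $(h_0,\ldots,h_k)$ has the same law under $\mu_1$ and $\mu_2$. This is assumed for $k=0$, so let $k\ge1$. Extend both measures by the first part of Lemma \ref{attach}. Couple the extensions, denoted by $f$ and $g$, so that they agree on the lines $0,\ldots,k-1$ and are conditionally independent given these lines. The coupling is stationary.

Once the lower line of a $\sT$-row is fixed, the weight of its site $x$ is a function of $\big(j(x),j(x+1)\big)$. It vanishes at exactly one of the four points of $\{0,1\}^2$, namely the one for which the upper profile would not be a line. A positive function on the other three points is a product of a function of $j(x)$ and a function of $j(x+1)$. Thus, on the half-plane $\{y\ge k\}$, both $f$ and $g$ are governed by the weights of the convex model, multiplied by single-site factors along $y=k$ that are the same for both. Such factors are unaffected by exchanging $f$ and $g$. So (S) and (R) hold for the graphs $\cO(f,g)$ and $\cO(g,f)$ on this half-plane.

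We claim that, almost surely, at most one of these two graphs has an infinite cluster meeting the line $y=k$. Otherwise, by stationarity, the sites of this line that lie in infinite clusters switch from one graph to the other with positive density. If two sites in infinite clusters of $\cO(f,g)$ are separated by a site in an infinite cluster of $\cO(g,f)$, then they lie in different clusters, by planarity. So the expected number of distinct infinite clusters of $\cO(f,g)$ meeting $[-n,n]\times\{k\}$ is at least $cn$, for some $c>0$ and all large $n$. Each of them reaches a vertical side of the rectangle $[-n,n]\times[k,y]$ or contains a run meeting its top side. Letting $n$ tend to $\infty$, we find that the mean number of runs per unit length is at least $c/2$ at every height $y$. This contradicts (R).

Let $f^*$ be obtained from $f$ by exchanging it with $g$ on all finite clusters. By the claim, almost surely either $f^*_k\le g_k$ or $f^*_k\ge g_k$ along the whole line. By (S), $f^*$ has the same law as $f$. Hence both $f_{k-1}-f^*_k$ and $f_{k-1}-g_k$ almost surely have horizontal average $t$. The stationary sequence $g_k-f^*_k$ thus has constant sign and average $0$, so it vanishes. This completes the induction. \qed

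\section{Line Marginals}
\label{Lines}

In this section we prove Proposition \ref{lineprop}. We show in Section \ref{Rough} that rough Gibbs measures for the convex model are vertically invariant. In Section \ref{Smooth} we give a criterion for roughness, which we verify in Section \ref{ProofLine}.

\subsection{Invariance of Rough Measures}
\label{Rough}

\begin{lem}
\label{rough}
A Gibbs measure for the convex model under which $h$ is almost surely rough is invariant under vertical translations.
\end{lem}

\begin{proof}
Let $e=(0,1)$ and $\Lambda_n'=\Lambda_n\cup(\Lambda_n+e)$. Sample $h$, and then sample $f$ and $\hat g$ independently from $\sG_{\Lambda_n'}(\cdot\,|\,h)$. Set $g=\hat g(\cdot+e)$. Configurations are nondecreasing in $y$, and for $v\notin\Lambda_n$ one of $v$ and $v+e$ lies outside of $\Lambda_n'$. Hence $f\le g$ off $\Lambda_n$. Given their values there, $f$ and $g$ are independent and follow the Gibbs laws on $\Lambda_n$.

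Fix a finite set $V\ni0$, and call a function $u:V\to\Z$ with $u(0)=0$ a \emph{pattern}. If $u,u'$ are patterns and $u+b\ge u'+b'$ for integers $b,b'$, then the four functions theorem gives
\begin{equation}
\label{fourfunctions}
\PP\big[f|_V=u+b,\ g|_V=u'+b'\big]\le\PP\big[f|_V=u'+b',\ g|_V=u+b\big],
\end{equation}
conditionally on the values off $\Lambda_n$.

Let $m^\pm(u,u')$ be the probability that $f$ and $g$ show the patterns $u$ and $u'$, and that $\pm\big(g(0)-f(0)\big)>0$. The variable $f(0)-\hat g(0)$ is symmetric, and its absolute value tends to $\infty$ in probability by Lemma \ref{dichotomy}. It differs from $f(0)-g(0)$ by a gap of $\hat g$, whose law does not depend on $n$. So the total masses of $m^+$ and $m^-$ both tend to $1/2$. Moreover, summing \eqref{fourfunctions} over $b-b'\ge\max(u'-u)$ gives $m^-(u,u')\le m^+(u',u)+o(1)$.

The patterns are tight, so these facts together imply that $\sum_{u,u'}\big|m^-(u,u')-m^+(u',u)\big|$ tends to $0$. The joint law of the two patterns is therefore asymptotically symmetric. Its marginals are the laws of the patterns of $h$ and of $h(\cdot+e)$, which must then coincide.
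\end{proof}

\subsection{A Criterion for Roughness}
\label{Smooth}

The purpose of this section is to prove the following proposition.

\begin{prop}
\label{criterion}
Let $(g,g')$ be a stationary, $\tau$-ergodic pair of configurations of the convex model with $g\le g'\le g+1$. Suppose that the law of each is a tame Gibbs measure, and that $\theta=\E\big[g'(0)-g(0)\big]$ satisfies $0<\theta<\min\{s,1-s\}$. Then $g$ and $g'$ are almost surely rough.
\end{prop}

We begin with a uniqueness statement for infinite clusters. It follows the arguments of Newman--Schulman \cite{NS} and Burton--Keane \cite{BK}, with (R) replacing vertical translation invariance.

\begin{lem}
\label{oneend}
Let $(f,g)$ be a stationary Gibbs pair with $g$ tame, and write $\cO=\cO(f,g)$. Almost surely, for every finite set $B$, the graph $\cO\setminus B$ has at most one infinite component.
\end{lem}

\begin{proof}
Fix a box $B$, and let $\Gamma$ be the smallest function, with values in $\Z\cup\{-\infty\}$, that obeys the constraints of the convex model and exceeds $f$ on $B$. The lines of $g$ have density $s\in(0,1)$ and its columns diverge, so $g\vee\Gamma$ differs from $g$ at finitely many sites. After also decreasing some of the $U_e$, we obtain a finite modification that adds all edges of $B$ to $\cO$ and removes nothing. Likewise, lowering $g$ gives a finite modification that removes $B$ from $\cO$ and adds nothing.

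The number of infinite clusters of $\cO$ is $\tau$-invariant, so it is almost surely unaffected by finite modifications. The first modification shows that it is $0$, $1$, or $\infty$. Once $\infty$ is excluded, the second one yields the lemma.

Suppose that there are infinitely many infinite clusters with positive probability. Join three of them by the first modification. The resulting cluster contains a finite connected set whose removal leaves at least three infinite components; take any that includes all of its vertices at which something was changed. So there is a box $B'$ that contains such a set with positive probability.

Choose $y_-<y_+$ with $B'$ strictly between these heights, and consider the disjoint horizontal translates of $B'$ inside $[-n,n]\times[y_-,y_+]$. Contract one such set in each translate that has one. Also contract each run on the top and bottom sides of the rectangle. By the counting lemma of \cite{BK}, the number of contracted sets in the translates is at most the number of these runs plus the number of sites on the vertical sides. Taking expectations and letting $n$ tend to $\infty$ gives a positive lower bound, independent of $y_\pm$, on the sum of the mean numbers of runs per unit length at the heights $y_-$ and $y_+$. This contradicts (R).
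\end{proof}

Next we assign an orientation to an infinite cluster. Fix a box $B$ and a disjoint translate $B_z=B+(z,0)$. A \emph{tripod} in $\cO$ consists of three self-avoiding paths from a common vertex, otherwise disjoint, in $\cO\setminus(B\cup B_z)$. The first and second end next to $B$ and $B_z$, and each is prolonged by one lattice edge into its box; the third is infinite. The \emph{sign} of the tripod is $+$ or $-$ according to the cyclic order in which the three paths leave their common vertex.

Contract $B$ and $B_z$ to points and add a point at infinity. Two vertex-disjoint tripods then form an embedding of $K_{2,3}$ in the sphere, so they have opposite signs.

\begin{lem}
\label{tripod}
In the setting of Lemma \ref{oneend}, suppose that $\cO$ almost surely has an infinite cluster. Then the probability that it contains a tripod tends to $1$, if first $z$ and then $B$ tend to infinity.
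\end{lem}

\begin{proof}
The finite components of $\cO\setminus B_z$ that are adjacent to $B_z$ form a finite set. By stationarity, the probability that this set meets $B$ tends to $0$ as $z$ tends to $\infty$. If it does not, and if $B$ meets the infinite cluster, then $B$ is adjacent to an infinite component of $\cO\setminus(B\cup B_z)$. The same holds with the two boxes interchanged. By Lemma \ref{oneend}, these two components coincide. An infinite component adjacent to both boxes contains a tripod.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Suppose otherwise. Then, by ergodicity, the four configurations
\begin{equation*}
u_1=g; \qquad u_2=g'; \qquad u_3=\tau g; \qquad u_4=\tau g'
\end{equation*}
are almost surely smooth. They satisfy $u_1\le u_2\le u_4$, $u_3\le u_4$, and $u_3\le u_1+1$. The states $\lambda_{u_i}$ from Lemma \ref{dichotomy} satisfy the same relations with respect to $\preceq$. Consider the five pairs
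\begin{equation}
\label{chain}
(u_1,u_3); \qquad (u_2,u_3); \qquad (u_2,u_1+1); \qquad (u_4,u_1+1); \qquad (u_3,u_1+1).
\end{equation}
For these pairs $(u,v)$, the values of $\E\big[v(0)-u(0)\big]$ are $s$, $s-\theta$, $1-\theta$, $1-s-\theta$, and $1-s$, which all lie in $(0,1)$. Call $(v,u+1)$ the \emph{dual} of $(u,v)$. The five dual pairs also have positive mean difference.

Let $(u,v)$ be any of these ten pairs. We claim that $\lambda_v\not\preceq\lambda_u$ almost surely. Indeed, by the Gibbs property, the bounded variable $f(0)-u(0)$ has mean $0$ when $f$ is sampled from $\sG_{\Lambda_n}(\cdot\,|\,u)$, and similarly for $v$. Therefore,
\begin{equation*}
\E\big[v(0)-u(0)\big]=\E\bigg[\sum_{k\in\Z}\Big(\sG_{\Lambda_n}\big(f(0)>k\,|\,v\big)-\sG_{\Lambda_n}\big(f(0)>k\,|\,u\big)\Big)\bigg].
\end{equation*}
Since $|u-v|\le2$, monotonicity bounds the $k$-th term in absolute value by $\sG_{\Lambda_n}\big(|f(0)-k|\le2\,|\,u\big)$. By tightness we may let $n$ tend to $\infty$, replacing the kernels by $\lambda_v$ and $\lambda_u$. As the left side is positive, $\lambda_v\preceq\lambda_u$ fails with positive probability, and so almost surely by ergodicity.

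Given the states, sample $f$ from $\lambda_u$ and $f'$ from $\lambda_v$ independently. If $\cO(f,f')$ had no infinite cluster, then (S) would give $\lambda_v\preceq\lambda_u$. The existence of an infinite cluster is a tail event for this product of extremal measures, so it has conditional probability $1$. After averaging over the states, $(f,f')$ is a stationary Gibbs pair in which $f'$ has the law of $v$, and so is tame. By Lemma \ref{tripod} and Markov's inequality, we may fix $B$, $z$, and a realization of the states such that, for all ten pairs, $\cO(f,f')$ contains a tripod with probability greater than $3/4$.

Let $\mathcal{E}^\pm$ be the event that it contains a tripod of sign $\pm$. Say that a pair \emph{has sign} $\pm$ if $\PP[\mathcal{E}^\pm]>1/2$. States are positively associated, being limits of the $\sG_{\Lambda_n}$, and the events $\mathcal{E}^\pm$ are increasing in $f'$ and decreasing in $f$ and the $U_e$. Hence
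\begin{equation*}
\big(1-\PP[\mathcal{E}^+]\big)\big(1-\PP[\mathcal{E}^-]\big)\le1-\PP[\mathcal{E}^+\cup\mathcal{E}^-]<\frac14,
\end{equation*}
and each of the ten pairs has at least one sign.

The graphs $\cO(f,f')$ and $\cO(f',f+1)$ are vertex-disjoint, so they cannot contain tripods of the same sign. Thus a pair and its dual cannot share a sign. It follows that each pair in \eqref{chain} has exactly one sign, and that its dual has the opposite one.

Two consecutive pairs in \eqref{chain} have one entry in common, and their other entries are ordered. Under a monotone coupling of the states, one of the two graphs then contains the other. So consecutive pairs have the same sign. But the last pair in \eqref{chain} is the dual of the first, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{lineprop}}
\label{ProofLine}

Fix $\varepsilon>0$, and consider the measure from the second part of Lemma \ref{attach}. Its $\sT'$-row is bounded by $h_1$ and $h_2$. Write $j=h_1-h_2$, and let $\theta$ be the horizontal average of $1-j$. The role of this row is to supply the pair required by Proposition \ref{criterion}.

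\begin{lem}
\label{smallflux}
We have $\theta>0$ almost surely. If $\beta$ is sufficiently small, then $\E[\theta]\le\varepsilon$.
\end{lem}

\begin{proof}
Suppose that $j\equiv1$. Choose a site $x$ at which $h_2$ has a hole to its left and a particle to its right. Raise by one all heights $h(x,y)$ with $y\ge2$ that equal $h_2(x)$; there are finitely many, by tameness. This is a valid modification, after which $j(x)=0$. If $j\equiv0$, then we may instead lower $h_2$ at a site with a particle to its left and a hole to its right. So both of these $\tau$-invariant events are null. By stationarity, $\theta>0$, and all maximal intervals of zeros of $j$ are finite.

Let $[x_1,x_2]$ be such an interval, and set $P=h_1(x_2)-h_1(x_1)$. Lowering $h_2$ by one on it gives a valid configuration, and does not decrease the weight of the $\sC$-row above. Before this change, the sites $x_1-1,\ldots,x_2$ of the $\sT'$-row have total weight at most $\beta q^P$. After it, they have total weight at least $(1-\beta)^{x_2-x_1+1}$. So, given $h_1$, the probability that $[x_1,x_2]$ is a maximal interval of zeros is at most
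\begin{equation*}
\beta q^P(1-\beta)^{-(x_2-x_1+1)}.
\end{equation*}

The law of $h_1$ is the line marginal of $\mu$, which does not depend on $\beta$. Choose $K$ such that, with probability at least $1-\varepsilon/2$, we have $P\ge s(x_2-x_1)/2-K$ for all intervals containing $0$. If $1-\beta\ge q^{s/4}$, then on this event the displayed bounds sum to at most $\beta$ times a constant depending only on $q$, $s$, and $K$. So $\E[\theta]=\PP\big[j(0)=0\big]\le\varepsilon$ for small $\beta$.
\end{proof}

Fix such a $\beta$. Using Lemma \ref{exchange}, move the $\sT$-row downward through the $\sC$-rows, one at a time. Each line is resampled at most once. In the limit we obtain a stationary Gibbs measure for the word $\cdots\sC\sC\sT'\sC\sC\cdots$, in which $h_1,h_2,\ldots$ are unchanged. Each new line is within distance $1$ of the original line below it, so this measure is tame.

Starting from it, move the $\sT'$-row upward to infinity, and call the resulting configuration of the convex model $g$. Conditionally independently, move it downward to infinity instead, and call the result $g'-1$. Index the lines so that $g_0=h_1$ and $g'_0=h_2+1$. The laws of $g$ and $g'$ are Gibbs, and the pair is stationary. For each $y$, the lines $g_y$ and $g'_y-1$ bound the $\sT'$-row at some stage of one of the two procedures. Hence $g\le g'\le g+1$. In particular both laws are tame, and the horizontal average of $g'_0-g_0$ is $\theta$.

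Applying Proposition \ref{criterion} to the $\tau$-ergodic components of $(g,g')$, and using Lemma \ref{smallflux}, we deduce that
\begin{equation*}
\PP[g'\text{ is smooth}]\le\PP\big[\theta\ge\min\{s,1-s\}\big]\le\varepsilon', \qquad \text{where} \quad \varepsilon'=\frac{\varepsilon}{\min\{s,1-s\}}.
\end{equation*}
Roughness is a tail event. So, by Lemma \ref{rough}, the restriction of the law of $g'$ to this event is invariant under vertical translations. This restriction is therefore dominated by every vertical translate of the law of $g'$. Since $g'_y=h_{y+2}+1$ for $y\ge0$, the averages of these translates converge to $\pi$ by Lemma \ref{attach}. Thus the restriction is dominated by $\pi$, and the law of $g'$ is within $\varepsilon'$ of $\pi$ in total variation.

Finally, $h_1$ and $g'_0$ differ at any given site with probability at most $\varepsilon$. So, on any interval of $n$ sites, the line marginal of $\mu$ is within $\varepsilon'+n\varepsilon$ of $\nu$ in total variation. Letting $\varepsilon$ tend to $0$ proves the proposition. \qed

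\end{document}
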